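\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BN}{\mathbb{N}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\CB}{\mathscr{B}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\CD}{\mathscr{D}}
\newcommand{\CE}{\mathscr{E}}
\newcommand{\CR}{\mathscr{R}}
\newcommand{\CX}{\mathscr{X}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\blambda}{\boldsymbol{\lambda}}
\newcommand{\e}{\textup{e}}
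\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Linnik's problem beyond the Weyl bound]{Linnik's problem beyond the Weyl bound for factorisable integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a positive definite integral ternary quadratic form. We count the solutions of $F(\bx)=N$ in small caps and thin zones, with an error term that improves when $N$ factorises. On the sphere, the Weyl bound for quadratic twists gives equidistribution in caps of radius $N^{-1/24+\eps}$, and the Lindel\"of hypothesis would give $N^{-1/8+\eps}$. We pass the exponent $1/24$ whenever $N$ has a divisor $N^\theta$ with $1/6<\theta<1/3$. We reach $1/16$ for every smooth $N$, and $1/8$, unconditionally, for every $N$ with a square divisor of size at least $\sqrt N$. In Linnik's problem on two squares and a microsquare, the exponent $4/9$ drops to $2/5$ and to $1/3$ respectively.
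\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a positive definite integral ternary quadratic form $F$ and a modulus $L\in\BN$. For $N\in\BN$ and $\blambda\in\BZ^3$, put
$$\CR(N):=\{\bx\in\BZ^3:F(\bx)=N,\ \bx\equiv\blambda\bmod L\},\qquad r(N):=\#\CR(N).$$
The form $F$ makes $\BR^3$ a Euclidean space. We write $V_1:=(F=1)$ for its unit sphere and $\sigma$ for the invariant probability measure on $V_1$. Linnik \cite{Linnik} asked how the points $\bx/\sqrt N$, $\bx\in\CR(N)$, are spread over $V_1$.

We test them against shrinking sets. Given $\bxi\in V_1$, let $\vartheta_{\bx}\in[0,\pi]$ be the angle between $\bx$ and $\bxi$. A \emph{zone of width $\delta$} is a set
$$Z=\{\bt\in V_1:\alpha\leqslant\vartheta_{\bt}\leqslant\alpha+\delta\},\qquad 0\leqslant\alpha<\alpha+\delta\leqslant\pi.$$
When $\alpha=0$ it is the \emph{cap} of radius $\delta$ centred at $\bxi$. Our counting function is
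\begin{equation}\label{eq:counting}
\Gamma_Z(N):=\#\{\bx\in\CR(N):\bx/\sqrt N\in Z\}.
\end{equation}

For fixed $Z$, equidistribution is due to Duke, Schulze-Pillot, Golubeva and Fomenko \cite{Duke,DSP,GF}, following Iwaniec \cite{Iwaniec}. The quantitative question is how fast $Z$ may shrink. For sums of three squares, Bourgain, Rudnick and Sarnak \cite{BRS} conjecture that every cap of radius $N^{-1/4+\eps}$ contains a point. Humphries and Radziwi\l\l{} \cite{HR} prove equidistribution in caps of radius $N^{-1/24+\eps}$ for square-free $N\equiv3\bmod 8$. They use the cubic moment behind the Weyl bound of Conrey--Iwaniec \cite{CI} and Young \cite{Young}. Under the generalised Lindel\"of hypothesis their radius becomes $N^{-1/8+\eps}$. When $N$ is a perfect square, Deligne's theorem can replace that hypothesis; see Lubotzky--Phillips--Sarnak \cite{LPS} and Burrin--Gr\"obner \cite{BG}.

Huang \cite{Huang} approached Linnik's problem through the circle method and sums of Sali\'e sums. He treats forms of any signature, a fixed weight function and $N=m_0p_0^{2h}$ with $m_0,p_0$ fixed, and he saves a power of $\log N$. He suggests that his argument allows the square-free part of $N$ to grow slowly, and that more general $N$ may require the Riemann hypothesis.

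In this article we show that Sali\'e sums give a large power saving as soon as $N$ has a divisor of suitable size. For such $N$ they lead to smaller caps than the Weyl bound does.

\subsection{Main results on equidistribution at small scales}

Let $\Delta_F$ be the determinant of the Hessian matrix of $F$, and let $\Omega:=2L\Delta_F$. Let $m$ be the largest integer prime to $\Omega$ whose square divides $N$. We write
\begin{equation}\label{eq:factor}
N=m^2n,\qquad\text{and choose}\quad d\mid n\quad\text{with}\quad(d,\Omega)=1.
\end{equation}
Then $d$ is square-free and $(d,n/d)=1$.

\begin{theorem}\label{thm:main}
Let $N,m,d$ be as in \eqref{eq:factor}, and let $Z$ be a zone of width $\delta$. Assume that
\begin{equation}\label{eq:E}
E:=\frac1{\sigma(Z)}\left(\frac{d}{\delta^2\sqrt N}+\frac1{m\sqrt d}\right)\leqslant1.
\end{equation}
Then
$$\Gamma_Z(N)=\sigma(Z)\left(r(N)+O\big(N^{\frac12+\eps}E^{\frac15}\big)\right).$$
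The implied constant is effective and depends only on $F$, $L$ and $\eps$.
\end{theorem}

The main term involves $r(N)$ itself, so no local or Brauer--Manin hypothesis is needed. Equidistribution follows whenever $r(N)\gg N^{1/2-\eps}$ and $E$ is at most a fixed negative power of $N$.

We make this explicit for $F=x_1^2+x_2^2+x_3^2$. For $N\not\equiv0,4,7\bmod8$, let $\CE(N)$ be the set of points $\bx/\sqrt N$, where $\bx$ runs over the primitive solutions of $F(\bx)=N$.

\begin{theorem}\label{thm:caps}
Fix $\eps>0$, and let $N\to\infty$ with $N\not\equiv0,4,7\bmod 8$. Then
$$\#(\CE(N)\cap Z)\sim\sigma(Z)\,\#\CE(N),$$
uniformly for all caps $Z$ of radius at least $N^{-\kappa+\eps}$, in each of the following cases:
\begin{enumerate}
\item $N$ has no prime factor larger than $N^\eps$, and $\kappa=\frac1{16}$;
\item $N$ has a divisor $N^\theta$, and $\kappa=\min\left(\frac\theta4,\frac18-\frac\theta4\right)$;
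\item $N$ is divisible by a square which is at least $N^{1/2}$, and $\kappa=\frac18$.
\end{enumerate}
\end{theorem}

In case (2) we have $\kappa>\frac1{24}$ exactly when $\frac16<\theta<\frac13$, and a positive proportion of the integers have such a divisor. Case (3) gives the Lindel\"of exponent. It covers all square-full $N$, and it lets the square-free part be as large as $\sqrt N$. In terms of the covering exponent of \cite{HR}, which is at most $6$ there and is conjectured to be $1$, cases (1) and (3) give the bounds $4$ and $2$.

Linnik also conjectured that one of the three squares can be taken of size $O(N^\eps)$. Humphries and Radziwi\l\l{} \cite{HR} obtain $|x_3|\leqslant N^{4/9+\eps}$, and $|x_3|\leqslant N^{1/3+\eps}$ under the Lindel\"of hypothesis. The latter bound is proved in \cite{BG} for primitive solutions when $N$ is an odd square.

\begin{theorem}\label{thm:micro}
Fix $\eps>0$. Every sufficiently large $N\not\equiv0,4,7\bmod8$ has a primitive representation $N=x_1^2+x_2^2+x_3^2$ with $0<x_3\leqslant N^{\omega+\eps}$, in each of the following cases:
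\begin{enumerate}
\item $N$ has no prime factor larger than $N^\eps$, and $\omega=\frac25$;
\item $N$ has a divisor $N^\theta$, and $\omega=\max\left(\frac12-\frac\theta2,\frac13+\frac\theta3\right)$;
\item $N$ is divisible by a square which is at least $N^{1/3}$, and $\omega=\frac13$.
\end{enumerate}
\end{theorem}

In case (2) we have $\omega<\frac49$ exactly when $\frac19<\theta<\frac13$. The conjecture itself is known outside a set of density zero, by Wooley \cite{Wooley}. Our statements concern every individual $N$ of the given shape.

\subsection{Methods of proof and comments}

A cap of radius $1/T$ is detected by harmonics of degree up to $T$. These correspond to about $T^2$ modular forms. The exponent $\frac1{24}$ comes from allowing all of their twisted central values to be as large as the Weyl bound $N^{1/3}$. To do better, we show that most of these values are smaller.

We apply the Petersson formula in half-integral weight after raising the level, as Iwaniec \cite{Iwaniec} does. He raises it by auxiliary primes, and then looks for cancellation among Sali\'e sums. We raise it by a divisor $d$ of $N$. The Sali\'e sums then vanish unless the modulus is divisible by $d^2$, and estimating the rest trivially already saves $\sqrt d$. This amounts to applying the operator $U_d$, and it is comparable to Heath-Brown's use of a divisor of the conductor \cite{HB}.

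The saving is useful only if nothing is lost in $T$, and this takes two further steps. First, we average the Petersson formula over the weight, in the manner of \cite[Chapter 5]{Topics}. The off-diagonal bound for the whole family is then no larger than for a single form (see Remark \ref{rmk:L}). Second, we bound the Petersson norms of the zonal theta series on average over the degree, uniformly in the centre $\bxi$. This is done by counting pairs of short lattice vectors, in the spirit of \cite{KNS}. The square part of $N$ is handled by the Shimura correspondence and Deligne's theorem, as in \cite{DSP,BG}.

The method has clear limits. It gives nothing when $N$ is prime, and we have not been able to pass $\frac1{24}$ for all $N$. It never goes beyond the Lindel\"of exponent $\frac18$. We also treat only definite forms, with $L$ fixed.

\subsection{Plan of the article}
In \S\ref{se:petersson} we bound Fourier coefficients of half-integral weight on average over the weight. In \S\ref{se:counting} we estimate the norms of the theta series and deduce a bound for Weyl sums. Theorems \ref{thm:main}, \ref{thm:caps} and \ref{thm:micro} are proved in \S\ref{se:complete}.

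\subsection{Notation}
We write $\e(t):=e^{2\pi it}$ and $\e_c(t):=\e(t/c)$. The letter $p$ denotes a prime and $\tau$ the divisor function. The condition $\nu\sim T$ means that $\nu$ is an integer with $T\leqslant\nu<2T$. The inner product $\langle\cdot,\cdot\rangle$ on $\BR^3$ satisfies $\langle\bx,\bx\rangle=|\bx|^2=F(\bx)$. We denote by $P_\nu$ the Legendre polynomial of degree $\nu$, and by $\nabla^2$ the Laplacian on $V_1$. Implied constants may depend on $F,L,\eps$, and in \S\ref{se:petersson} on the level $M$. They never depend on $\bxi$, $d$ or the weight.

\section{The Petersson formula at a ramified level}\label{se:petersson}

Fix a multiple $M$ of $4$ and an even character $\chi\bmod M$. For $\nu\in\BN$ we always put
$$k:=\nu+\tfrac32\geqslant\tfrac52,\qquad\gamma_k:=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}.$$
Let $S_k(M,\chi)$ be Shimura's space of cusp forms $f(z)=\sum_{n\geqslant1}a_f(n)\e(nz)$, with the norm
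$$\|f\|_M^2:=\int_{\Gamma_0(M)\backslash\BH}|f(z)|^2y^{k-2}\dd x\dd y.$$
With $f$ running over an orthonormal basis, we define
\begin{equation}\label{eq:B}
\CB_k(n;M):=\gamma_kn^{1-k}\sum_f|a_f(n)|^2=\gamma_kn^{1-k}\sup_{\|g\|_M\leqslant1}|a_g(n)|^2.
\end{equation}
The Petersson formula (\cite[Theorem 3.6]{Topics}, cf.\ \cite[Lemma 1]{Iwaniec}) states that
\begin{equation}\label{eq:Petersson}
\CB_k(n;M)=1+2\pi i^{-k}\sum_{\substack{c\geqslant1\\M\mid c}}\frac{K_k(n;c)}{c}J_{k-1}\left(\frac{4\pi n}{c}\right),
\end{equation}
where the series converges absolutely and
$$K_k(n;c):=\sum_{\substack{1\leqslant a\leqslant c\\(a,c)=1}}\overline\chi(a)\left(\frac ca\right)\iota_a^{2k}\,\e_c\big(n(a+\overline a)\big).$$
Here $\iota_a$ is $1$ or $i$ according as $a\equiv1$ or $3\bmod4$. Thus $K_k(n;c)$ depends on $k$ only through the parity of $\nu$.

\subsection{Sali\'e sums at ramified moduli}

\begin{lemma}\label{le:Salie}
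Let $d$ be a square-free divisor of $n$ with $(d,Mn/d)=1$. For $X\geqslant1$ we have
$$\sum_{\substack{c\leqslant X\\Md\mid c}}\frac{|K_k(n;c)|}{\sqrt c}\ll\frac{X}{d^{3/2}}(nX)^\eps.$$
\end{lemma}

\begin{proof}
Write $c=c_0c_1$ with $c_0\mid M^\infty$ and $(c_1,M)=1$. By quadratic reciprocity, $\overline\chi(a)(\frac ca)\iota_a^{2k}$ is the product of $(\frac a{c_1})$ and a function of $a\bmod c_0$ of absolute value $1$. The Chinese remainder theorem gives
$$|K_k(n;c)|\leqslant c_0\prod_{p^j\|c_1}|K_p|,\qquad K_p:=\sum_{\substack{a\bmod p^j\\p\nmid a}}\left(\frac ap\right)^j\e_{p^j}\big(u_pn(a+\overline a)\big),$$
with certain integers $u_p$ prime to $p$.

We have $|K_p|\leqslant2(n,p^j)^{1/2}p^{j/2}$. This is trivial if $p^j\mid n$. If $p^i\|n$ with $i<j$, then $K_p$ is $p^i$ times a sum modulo $p^{j-i}$ with unit coefficients. That sum is at most $2p^{(j-i)/2}$ in absolute value, by the bounds of Weil and Sali\'e if $j-i=1$ and by stationary phase otherwise (see \cite[Chapters 11 and 12]{IK}).

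If $p\mid n$ and $j=1$, then $K_p=\sum_a(\frac ap)=0$. So only moduli $c=c_0d^2c'$ contribute. For these we have $(n,c_1)=d\,(n/d,c')$. Since $\sum_{c'\leqslant Y}(n,c')\leqslant\tau(n)Y$ for all $Y>0$, the sum in the lemma is
$$\ll X^\eps d^{\frac12}\sum_{c_0\mid M^\infty}c_0^{\frac12}\sum_{c'\leqslant X/(c_0d^2)}(n,c')^{\frac12}\ll\frac{\tau(n)X^{1+\eps}}{d^{3/2}}\sum_{c_0\mid M^\infty}c_0^{-\frac12}.$$
The last series converges.
\end{proof}

\subsection{Sums of Bessel functions}

Fix a smooth function $h\geqslant0$, supported in $[\frac12,4]$ and equal to $1$ on $[1,3]$. Put $\widetilde J_\mu:=i^{-\mu}J_\mu$. For $T\geqslant1$ and $\nu_0\in\{0,1\}$, let
$$W(x):=\sum_{\substack{\nu\geqslant1\\\nu\equiv\nu_0\bmod2}}h\left(\frac{\nu+1/2}{T}\right)\widetilde J_{\nu+1/2}(x).$$

\begin{lemma}\label{le:Bessel}
Uniformly for $x>0$ and $T\geqslant1$, we have
$$W(x)\ll\frac T{\sqrt x}\min\left(1,\frac{x^2}{T^4}\right).$$
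\end{lemma}

\begin{proof}
If $T\leqslant20$, only finitely many orders $\mu\geqslant\frac32$ occur, and each satisfies $J_\mu(x)\ll\min(x^{-1/2},x^{3/2})$. So let $T>20$.

The recurrence $2\mu J_\mu(x)=x(J_{\mu-1}(x)+J_{\mu+1}(x))$ becomes
$$\widetilde J_\mu(x)=\frac{ix}{2\mu}\big(\widetilde J_{\mu+1}(x)-\widetilde J_{\mu-1}(x)\big).$$
Hence, for $g$ compactly supported in $(1,\infty)$,
$$\sum_{\mu\in\mu_0+2\BZ}g(\mu)\widetilde J_\mu(x)=\frac{ix}2\sum_{\mu\in\mu_0+1+2\BZ}(\CD g)(\mu)\widetilde J_\mu(x),$$
where
$$(\CD g)(\mu):=\frac{g(\mu-1)}{\mu-1}-\frac{g(\mu+1)}{\mu+1}.$$
If $g$ is supported on $\mu\asymp T$ and $g^{(l)}\ll_lBT^{-l}$ for all $l\geqslant0$, then $(\CD g)^{(l)}\ll_lBT^{-2-l}$. Starting from $g(\mu)=h(\mu/T)$ and iterating, we get
$$W(x)\ll T\left(\frac x{T^2}\right)^j\max_{T/4\leqslant\mu\leqslant5T}|J_\mu(x)|\qquad(0\leqslant j\leqslant3).$$
If $x\geqslant10T$, we use $|J_\mu(x)|\leqslant(x^2-\mu^2)^{-1/4}\ll x^{-1/2}$ (see \cite[\S13.74]{Watson}) and take $j=0$ or $j=2$. If $x<10T$, we use $|J_\mu(x)|\leqslant1$ and take $j=3$. This gives $W(x)\ll x^3T^{-5}\ll x^{3/2}T^{-3}$, as required.
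\end{proof}

\subsection{Fourier coefficients on average over the weight}

The square part of the index costs essentially nothing.

\begin{lemma}\label{le:Deligne}
Suppose that $(m,M)=1$ and that $p^2\nmid n$ for every $p\mid m$. Then
$$\CB_k(m^2n;M)\leqslant\tau(m^2)^2\,\CB_k(n;M).$$
\end{lemma}

\begin{proof}
The Hecke operators $T(p^2)$ with $p\nmid M$ are normal and commute. So we may compute \eqref{eq:B} with a basis of common eigenforms. Let $f$ be one of them, with eigenvalues $\omega_p$. By \cite[Theorem 1.7 and Corollary 1.8]{Shimura}, if $p\nmid M$ and $p^2\nmid t$, then
$$\sum_{j\geqslant0}a_f(tp^{2j})X^j=a_f(t)\,\frac{1-\psi p^{k-3/2}X}{1-\omega_pX+\chi(p)^2p^{2k-2}X^2}$$
for a number $\psi$ with $|\psi|\leqslant1$. As $k\geqslant\frac52$, the Shimura correspondence \cite{Shimura} shows that $\omega_p$ is a Hecke eigenvalue of a cusp form of weight $2k-1$ and character $\chi^2$. By Deligne's theorem \cite{Deligne}, both reciprocal roots of the denominator have absolute value $p^{k-1}$. Hence
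$$|a_f(tp^{2j})|\leqslant(2j+1)p^{j(k-1)}|a_f(t)|.$$
Applying this to each $p\mid m$ gives $|a_f(m^2n)|\leqslant\tau(m^2)m^{k-1}|a_f(n)|$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:moment}
Let $N=m^2n$, with $m$ as in Lemma \ref{le:Deligne} and $d$ as in Lemma \ref{le:Salie}. For $T\geqslant1$ we have
$$\sum_{\nu\sim T}\CB_{k}(N;M)\ll N^\eps\left(dT+\frac1T\sqrt{\frac nd}\right).$$
\end{proposition}

\begin{proof}
By Lemma \ref{le:Deligne} we may assume that $N=n$. We have $S_k(M,\chi)\subset S_k(Md,\chi)$, and this inclusion multiplies squared norms by $[\Gamma_0(M):\Gamma_0(Md)]\ll d^{1+\eps}$. So \eqref{eq:B} gives
\begin{equation}\label{eq:raise}
\CB_k(n;M)\ll d^{1+\eps}\,\CB_k(n;Md).
\end{equation}
Fix the parity $\nu_0$ of $\nu$. By positivity, we may replace the condition $\nu\sim T$ by the weight $h((\nu+\frac12)/T)$. We apply \eqref{eq:Petersson} at level $Md$, and recall that $K_k(n;c)$ does not vary within a parity class. With $C:=n/T^2$, Lemma \ref{le:Bessel} gives
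\begin{align*}
\sum_{\substack{\nu\sim T\\\nu\equiv\nu_0\bmod2}}\CB_k(n;Md)&\ll T+\sum_{Md\mid c}\frac{|K_k(n;c)|}c\left|W\left(\frac{4\pi n}c\right)\right|\\
&\ll T+\frac T{\sqrt n}\sum_{Md\mid c}\frac{|K_k(n;c)|}{\sqrt c}\min\left(1,\frac{C^2}{c^2}\right).
\end{align*}
By Lemma \ref{le:Salie} and a dyadic decomposition, the last sum is $O(n^\eps d^{-3/2}C)$. The right-hand side is therefore $O(T+n^{1/2+\eps}d^{-3/2}T^{-1})$. We conclude by \eqref{eq:raise}.
\end{proof}

\begin{remark}\label{rmk:L}
We explain how this compares with the Weyl bound. Let $D$ be an odd fundamental discriminant and let $d\mid D$. Take $M=4$ and keep only the forms in Kohnen's plus space. By the Kohnen--Zagier formula \cite{KZ}, Proposition \ref{prop:moment} gives
$$\sum_{\substack{\ell\sim T\\(-1)^\ell D>0}}\ \sum_f\frac{L(\frac12,f\otimes\chi_D)}{L(1,\operatorname{Sym}^2f)}\ll|D|^\eps\left(dT^2+\sqrt{|D|/d}\right),$$
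where $f$ runs over the Hecke cusp forms of level one and weight $2\ell$. If $D$ is smooth and $T\leqslant|D|^{1/4}$, the best choice of $d$ makes the right-hand side about $T^{2/3}|D|^{1/3}$. The average term is then at most about $|D|^{1/3}T^{-4/3}$. We shall not need this reformulation.
\end{remark}

\section{Counting integral points in zones}\label{se:counting}

From now on $N,m,n,d$ are as in \eqref{eq:factor}. For $\bxi\in V_1$ and $\nu\in\BN$, define the Weyl sum
$$S_\nu(N):=\sum_{\bx\in\CR(N)}P_\nu(\cos\vartheta_{\bx}).$$
All of our results follow from the next estimate.

\begin{theorem}\label{thm:Weyl}
Uniformly for $\bxi\in V_1$ and $T\geqslant1$, we have
$$\sum_{\nu\sim T}|S_\nu(N)|\ll(NT)^\eps N^{\frac14}\left(dT^2+\sqrt{\frac nd}\right)^{\frac12}.$$
\end{theorem}

The sums $S_\nu(N)$ are generated by the theta series
$$\Theta_\nu(z):=\sum_{N\geqslant1}N^{\nu/2}S_\nu(N)\e(Nz),$$
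which is attached to the harmonic polynomial $|\bx|^\nu P_\nu(\cos\vartheta_{\bx})$. By \cite[\S2]{Shimura}, there is a multiple $M$ of $4$, depending only on $F$ and $L$ and composed of primes dividing $\Omega$, such that
\begin{equation}\label{eq:theta}
\Theta_\nu\in\bigoplus_{\chi\bmod M}S_k(M,\chi)\qquad\text{for all }\nu\geqslant1.
\end{equation}
Let $\|\Theta_\nu\|$ be its Petersson norm on $\Gamma_1(M)\backslash\BH$.

\begin{proposition}\label{prop:norm}
Uniformly for $\bxi\in V_1$ and $T\geqslant1$, we have
$$\sum_{\nu\sim T}\frac{\|\Theta_\nu\|^2}{\gamma_k}\ll T(\log2T)^3.$$
\end{proposition}

We prove Proposition \ref{prop:norm} in \S\S\ref{se:prelim}--\ref{se:pairs}, and deduce Theorem \ref{thm:Weyl} in \S\ref{se:Weyl}.

\subsection{Reduction to short vectors}\label{se:prelim}

Let $\Lambda:=L\BZ^3$, and let $\Lambda^*$ be its dual for the bilinear form $2\langle\cdot,\cdot\rangle$. Then $\Lambda\subset\BZ^3\subset\Lambda^*$. For $\bb\in\Lambda^*/\Lambda$ and $t>0$, put
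$$S_{\nu,\bb}(t):=\sum_{\substack{\bx\in\bb+\Lambda\\F(\bx)=t}}P_\nu(\cos\vartheta_{\bx}),\qquad\Theta_{\nu,\bb}(z):=\sum_{\substack{t>0\\t\in F(\bb)+\BZ}}t^{\nu/2}S_{\nu,\bb}(t)\e(tz).$$
Thus $\Theta_\nu=\Theta_{\nu,\blambda}$. By Poisson summation, the vector $(\Theta_{\nu,\bb})_{\bb}$ transforms with weight $k$ under the Weil representation, which is unitary (see \cite[Theorem 4.1]{Borcherds}). Hence $y^k\sum_{\bb}|\Theta_{\nu,\bb}(z)|^2$ is invariant under $\mathrm{SL}_2(\BZ)$.

The standard fundamental domain lies in the region $|x|\leqslant\frac12$, $y\geqslant\frac{\sqrt3}2$. Parseval's identity in $x$ therefore gives
$$\|\Theta_\nu\|^2\ll\sum_{\bb}\sum_tt^\nu|S_{\nu,\bb}(t)|^2\int_{\sqrt3/2}^\infty e^{-4\pi ty}y^{k-2}\dd y.$$
The integral is at most $\gamma_kt^{1-k}$. Using $e^{-4\pi ty}\leqslant e^{-\sqrt3\pi t}e^{-2\pi ty}$, we see that it is also at most $2^{k-1}e^{-\sqrt3\pi t}\gamma_kt^{1-k}$. If $\nu\sim T$ and $t>T$, then $2^{k-1}e^{-\sqrt3\pi t}\ll e^{-4t}$, while $S_{\nu,\bb}(t)\ll t^{3/2}$ trivially. Since $\nu+1-k=-\frac12$, we obtain
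\begin{equation}\label{eq:short}
\sum_{\nu\sim T}\frac{\|\Theta_\nu\|^2}{\gamma_k}\ll T+\sum_{\bb}\sum_{t\leqslant T}\frac1{\sqrt t}\sum_{\nu\sim T}|S_{\nu,\bb}(t)|^2.
\end{equation}

\subsection{A large sieve for Legendre polynomials}

\begin{lemma}\label{le:sieve}
For every finite set $\CX\subset\BR^3\setminus\{\boldsymbol0\}$ and every $T\geqslant1$, we have
$$\sum_{\nu\sim T}\Big|\sum_{\bx\in\CX}P_\nu(\cos\vartheta_{\bx})\Big|^2\ll\sum_{\substack{\bx,\bx'\in\CX\\|\vartheta_{\bx}-\vartheta_{\bx'}|\leqslant1/T}}\frac T{1+T\sin\vartheta_{\bx}}.$$
\end{lemma}

\begin{proof}
By duality, it suffices to bound $|\sum_{\bx\in\CX}G(\bx/|\bx|)|^2$, where
$$G(\bt):=\sum_{\nu\sim T}b_\nu P_\nu(\cos\vartheta_{\bt}),\qquad\sum_\nu|b_\nu|^2=1.$$
In $L^2(V_1,\sigma)$ we have $\|G\|_2^2=\sum_\nu|b_\nu|^2/(2\nu+1)\leqslant T^{-1}$ and $\|\nabla^2G\|_2\ll T^2\|G\|_2$.

Cut $V_1$ into $\lceil\pi T\rceil$ zones $Z_j$ of equal width about $\bxi$. Then $\sigma(Z_j)\asymp T^{-2}(1+T\sin\vartheta_{\bt})$ for every $\bt\in Z_j$. Let $B(\bt,\varrho)$ denote the cap with centre $\bt$ and radius $\varrho$. The interior elliptic estimate and the Sobolev embedding, rescaled by $T$, give
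$$\sup_{B(\bt,1/T)}|G|^2\ll T^2\int_{B(\bt,2/T)}\big(|G|^2+T^{-4}|\nabla^2G|^2\big)\dd\sigma.$$
As $G$ depends only on $\vartheta_{\bt}$, the left-hand side is at least $\sup_{Z_j}|G|^2$ when $\bt\in Z_j$. Integrating over $\bt$, we find that
$$\sum_j\sigma(Z_j)\sup_{Z_j}|G|^2\ll T^{-1}.$$
Let $n_j$ be the number of $\bx\in\CX$ with $\bx/|\bx|\in Z_j$. By Cauchy's inequality,
$$\Big|\sum_{\bx\in\CX}G(\bx/|\bx|)\Big|^2\leqslant\Big(\sum_jn_j\sup_{Z_j}|G|\Big)^2\ll\frac1T\sum_j\frac{n_j^2}{\sigma(Z_j)}.$$
This implies the lemma, because each $Z_j$ has width at most $1/T$.
\end{proof}

\subsection{Counting pairs of short vectors}\label{se:pairs}

\begin{lemma}\label{le:pairs}
Let $0<R\leqslant\sqrt T$ and $1/T\leqslant s\leqslant1$. The number of pairs $\bx,\bx'\in\Lambda^*\setminus\{\boldsymbol0\}$ with
$$|\bx|=|\bx'|\leqslant R,\qquad\sin\vartheta_{\bx}\leqslant s,\qquad|\vartheta_{\bx}-\vartheta_{\bx'}|\leqslant1/T$$
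is $O(RTs\log2T)$, uniformly in $\bxi$.
\end{lemma}

\begin{proof}
We may assume that $R\gg1$. Put $U:=Rs$. We have $\sin\vartheta\leqslant2s$ for all $\vartheta$ between $\vartheta_{\bx}$ and $\vartheta_{\bx'}$. So both vectors lie in the cylinder $\CC$ centred at the origin, with axis $\BR\bxi$, length $2R$ and radius $2U$. Moreover,
\begin{equation}\label{eq:slab}
|\langle\bx-\bx',\bxi\rangle|=|\bx|\,|\cos\vartheta_{\bx}-\cos\vartheta_{\bx'}|\leqslant2U/T\leqslant2.
\end{equation}
The number of pairs with $\bx=\bx'$ is $\ll R(1+U)^2\ll R+R^3s^2\ll RTs$.

Now suppose that $\bv:=\bx-\bx'\neq\boldsymbol0$. Then $|\bv|\leqslant6U$. Write $\bv$ as a positive multiple of a primitive vector $\bv_0\in\Lambda^*$. For any $Y>0$, the slab $|\langle\cdot,\bxi\rangle|\leqslant2$ contains $O(Y^2)$ non-zero points of $\Lambda^*$ of length at most $Y$. By \eqref{eq:slab}, summing over the possible $\bv$ gives
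\begin{equation}\label{eq:vsum}
\sum_{\bv}1\ll U^2,\qquad\sum_{\bv}\frac1{|\bv_0|}\leqslant\sum_{\bv_0}\frac{6U}{|\bv_0|^2}\ll U\log2T.
\end{equation}

Fix $\bv$. The pair is determined by $\bx+\bx'$, which is orthogonal to $\bv$ because $|\bx|=|\bx'|$. The dual of $\Lambda^*$ for $\langle\cdot,\cdot\rangle$ is $2\Lambda$. So the covolume of the plane lattice $\Lambda^*\cap\bv^\perp$ is that of $\Lambda^*$ times the length of a generator of $2\Lambda\cap\BR\bv$. Since $2\Lambda\subset\Lambda^*$, this covolume is $\gg|\bv_0|$.

The convex set $2\CC\cap\bv^\perp$ has diameter $O(R)$ and area $O(RU)$. If its lattice points are collinear, there are $O(R)$ of them. Otherwise there are $O(RU/|\bv_0|)$ of them, by Pick's theorem. By \eqref{eq:vsum}, the number of pairs with $\bx\neq\bx'$ is therefore
$$\ll\sum_{\bv}\left(R+\frac{RU}{|\bv_0|}\right)\ll RU^2\log2T\leqslant RTs\log2T.\qedhere$$
\end{proof}

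\begin{proof}[Proof of Proposition \ref{prop:norm}]
We apply Lemma \ref{le:sieve} to each inner sum in \eqref{eq:short}. This gives
$$\sum_{\nu\sim T}\frac{\|\Theta_\nu\|^2}{\gamma_k}\ll T+\sum_{\substack{\bx,\bx'\in\Lambda^*,\ 0<|\bx|=|\bx'|\leqslant\sqrt T\\|\vartheta_{\bx}-\vartheta_{\bx'}|\leqslant1/T}}\frac T{|\bx|(1+T\sin\vartheta_{\bx})}.$$
Split the sum into $O((\log2T)^2)$ ranges
$$R/2<|\bx|\leqslant R,\qquad s/2<\max(\sin\vartheta_{\bx},1/T)\leqslant s,$$
with $R\leqslant\sqrt T$ and $1/T\leqslant s\leqslant1$. In such a range each term is $O(1/(Rs))$. By Lemma \ref{le:pairs}, the range contributes $O(T\log2T)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Weyl}}\label{se:Weyl}

The decomposition \eqref{eq:theta} is orthogonal. We apply \eqref{eq:B} to each component of $\Theta_\nu$. The $N$-th coefficient of $\Theta_\nu$ is $N^{\nu/2}S_\nu(N)$, and $k-1-\nu=\frac12$, so
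$$|S_\nu(N)|^2\ll N^{\frac12}\,\frac{\|\Theta_\nu\|^2}{\gamma_k}\sum_{\chi\bmod M}\CB_k(N;M),$$
where $\CB_k(N;M)$ is formed with the even character $\chi$. By Cauchy's inequality,
$$\Big(\sum_{\nu\sim T}|S_\nu(N)|\Big)^2\ll N^{\frac12}\Big(\sum_{\nu\sim T}\frac{\|\Theta_\nu\|^2}{\gamma_k}\Big)\Big(\sum_{\chi\bmod M}\sum_{\nu\sim T}\CB_k(N;M)\Big).$$
Every prime factor of $M$ divides $\Omega$, so the data \eqref{eq:factor} satisfy the hypotheses of Proposition \ref{prop:moment}. That proposition and Proposition \ref{prop:norm} now give the theorem. \qed

\subsection{Proofs of the main theorems}\label{se:complete}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\eta:=E^{1/5}$ and $\varrho:=\eta\delta$. By \eqref{eq:E} we have $N^{-1/2}\leqslant E\leqslant1$ and $\delta\geqslant N^{-1/4}$. Hence $\eta\leqslant1$ and $\varrho\geqslant N^{-1}$.

Let $Z^+$ be the $\varrho$-neighbourhood of $Z$, and let $Z^-$ be the set of $\bt$ with $B(\bt,\varrho)\subset Z$. Convolve their indicator functions with a smooth non-negative radial bump function of mass $1$ at scale $\varrho$. We obtain smooth functions $w^\pm$ of $\vartheta_{\bt}$ such that
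$$0\leqslant w^-\leqslant\boldsymbol1_Z\leqslant w^+\leqslant1,\qquad\nabla^2w^\pm\ll\varrho^{-2}.$$
They are supported in a zone $Z'\supset Z$ of width at most $5\delta$. We have $\sigma(Z)\asymp\delta(\delta+\sin\alpha)$, and $\sin\vartheta_{\bt}\ll\delta+\sin\alpha$ on $Z'$. Therefore
$$\sigma(Z')\ll\sigma(Z),\qquad\int w^\pm\dd\sigma=\sigma(Z)(1+O(\eta)).$$

Let $w$ be either of $w^\pm$, and expand it as
$$w(\bt)=\sum_{\nu\geqslant0}\widehat w(\nu)P_\nu(\cos\vartheta_{\bt}),\qquad\widehat w(\nu)=(2\nu+1)\int w(\bt)P_\nu(\cos\vartheta_{\bt})\dd\sigma(\bt).$$
For $\nu\geqslant1$, Bernstein's inequality states that $P_\nu(\cos\vartheta)^2\sin\vartheta\leqslant2/(\pi\nu)$. With Cauchy's inequality it gives
$$\int_{Z'}|P_\nu(\cos\vartheta_{\bt})|\dd\sigma(\bt)\ll\left(\frac{\sigma(Z)\delta}\nu\right)^{\frac12}.$$
The function $P_\nu(\cos\vartheta_{\bt})$ has $\nabla^2$-eigenvalue $-\nu(\nu+1)$. Estimating $\widehat w(\nu)$ directly, or after one application of Green's identity, we find that
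$$\widehat w(\nu)\ll\big(\sigma(Z)\delta\nu\big)^{\frac12}\min\big(1,(\nu\varrho)^{-2}\big).$$
By Theorem \ref{thm:Weyl}, with $T$ running over $1,2,4,\dots$, we obtain
\begin{align*}
\sum_{\nu\geqslant1}\widehat w(\nu)S_\nu(N)&\ll\sum_T(NT)^\eps N^{\frac14}\big(\sigma(Z)\delta T\big)^{\frac12}\min\big(1,(T\varrho)^{-2}\big)\left(dT^2+\sqrt{\frac nd}\right)^{\frac12}\\
&\ll\eta^{-\frac32}\sigma(Z)^{\frac12}N^{\frac14+2\eps}\left(\frac d{\delta^2}+\sqrt{\frac nd}\right)^{\frac12}\\
&=\eta^{-\frac32}E^{\frac12}\sigma(Z)N^{\frac12+2\eps}.
\end{align*}
Here the sum is dominated by the terms with $T\asymp1/\varrho$, and we used $\sqrt{n/d}=\sqrt N/(m\sqrt d)$. Together with the standard bound $r(N)\ll N^{1/2+\eps}$, this shows that
$$\sum_{\bx\in\CR(N)}w^\pm\left(\frac{\bx}{\sqrt N}\right)=\sigma(Z)r(N)+O\left(\sigma(Z)N^{\frac12+2\eps}\big(\eta+\eta^{-\frac32}E^{\frac12}\big)\right).$$
Both terms in the last bracket equal $E^{1/5}$. The counting function \eqref{eq:counting} lies between the two sums, so the theorem follows.
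\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:caps} and \ref{thm:micro}]
Take $F=x_1^2+x_2^2+x_3^2$ and $L=1$, so that $\Omega$ is a power of $2$. Since $4\nmid N$, the number $m^2$ is the largest square dividing $N$. The Weyl sum over the primitive solutions is $\sum_{g\mid m}\mu(g)S_\nu(N/g^2)$. As $N/g^2=(m/g)^2n$, it satisfies the bound of Theorem \ref{thm:Weyl} with the same $n$ and $d$. So the proof of Theorem \ref{thm:main} applies without change to $\CE(N)$. By the theorems of Gauss and Siegel, $\#\CE(N)\gg N^{1/2-\eps'}$ for every $\eps'>0$. Therefore
\begin{equation}\label{eq:criterion}
\#(\CE(N)\cap Z)\sim\sigma(Z)\,\#\CE(N)\qquad\text{whenever }E\ll N^{-\eps}.
\end{equation}

Suppose that $N$ has a divisor $D=N^\theta$. Let $d$ be the product of the odd primes dividing both $D$ and $n$. Then $d\leqslant D$. The odd part of $D$ divides $m^2d$, so $m^2d\geqslant D/2$. Hence
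\begin{equation}\label{eq:Etheta}
E\ll\frac1{\sigma(Z)}\left(\delta^{-2}N^{\theta-\frac12}+N^{-\frac\theta2}\right).
\end{equation}
If instead we choose $d=1$, then
\begin{equation}\label{eq:Esquare}
E=\frac1{\sigma(Z)}\left(\delta^{-2}N^{-\frac12}+m^{-1}\right).
\end{equation}

For a cap of radius $\delta$ we have $\sigma(Z)\asymp\delta^2$. Cases (2) and (3) of Theorem \ref{thm:caps} now follow from \eqref{eq:criterion}, using \eqref{eq:Etheta} and \eqref{eq:Esquare} respectively. In case (1) there is a divisor with $\frac14\leqslant\theta\leqslant\frac14+\eps$. For $\delta\geqslant N^{-1/16+\eps}$, \eqref{eq:Etheta} then gives $E\ll N^{-3\eps}$.

In Theorem \ref{thm:micro} we may assume that $\omega+\eps<\frac12$, since the claim is otherwise trivial. Take $\bxi=(0,0,1)$, $\delta=\frac12N^{\omega-1/2+\eps}$ and
$$Z=\left\{\bt\in V_1:\tfrac\pi2-2\delta\leqslant\vartheta_{\bt}\leqslant\tfrac\pi2-\delta\right\}.$$
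Then $\sigma(Z)\asymp\delta$, and every point of $\CE(N)\cap Z$ gives a solution with $0<x_3\leqslant N^{\omega+\eps}$. We have $E\ll N^{-\eps}$, by \eqref{eq:Etheta} in case (2) and by \eqref{eq:Esquare} in case (3). In case (1) the same bound follows from \eqref{eq:Etheta}, on choosing a divisor with $\frac15\leqslant\theta\leqslant\frac15+\eps$. By \eqref{eq:criterion}, the set $\CE(N)\cap Z$ is non-empty for large $N$.
\end{proof}

\end{document}
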